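\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,23cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\K}{\mathcal K}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\nabla}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Optimal integrability with discontinuous integrand]
{Optimal Integrability for Convex Functionals with Discontinuous Integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}

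\begin{document}
\maketitle

\begin{center}
\begin{minipage}{12cm}
\small
\noindent{\bf Abstract.}
We find the best exponent of integrability for the gradients of local minimizers of
\[
u\mapsto\int_\Om f(x,\g u(x))\,dx ,
\]
where $f(x,z)$ is convex with $p$-growth in $z$ and only measurable in $x$. The result holds for every $p>1$, in every dimension and for vector-valued $u$, with a weak type estimate at the endpoint. The same method gives the exact threshold for very weak solutions, also for the $p$-Laplace operator. As a consequence we obtain the sharp modulus of continuity of a multiscale homogenized integrand under changes of the microstructure on a small set.
\end{minipage}
\end{center}

\bigskip
\tableofcontents

\section{Introduction}

\noindent
In a composite with many length scales, a small part of the volume may carry a large part of the energy. The strength of this concentration decides whether the material can be altered on a small set without changing its macroscopic response. The question is behind the homogenization theorem of Barchiesi \cite{Bar} for the functionals
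\begin{equation}\label{multi}
F_\e(u)=\int_\Om f\Bigl(x,\frac{x}{\rho_1(\e)},\ldots,\frac{x}{\rho_n(\e)},\g u(x)\Bigr)dx ,
\end{equation}
where $f$ is required to be continuous only after sets of small measure have been removed.

Our aim is to determine exactly how much concentration is possible. The answer must hold for any number of scales and any geometry. We therefore consider
\begin{equation}\label{fun}
F(u)=\int_\Om f(x,\g u(x))\,dx,\qquad u\in W^{1,p}(\Om,\R^m),
\end{equation}
with $\Om\subseteq\R^d$ bounded and open, under two assumptions only.

\begin{ass}\label{a1} $f(x,z)$ is measurable in $x$ and convex in $z$.\end{ass}
\begin{ass}\label{a2} There are $p\in(1,+\infty)$ and $0<c_1<c_2$ such that
$c_1|z|^p\le f(x,z)\le c_2(1+|z|^p)$ for all $x$ and $z$.\end{ass}

We prove that the gradient of every local minimizer lies in the Marcinkiewicz space $L^{q_+,\infty}_{loc}$, and that for $d\ge2$ it need not lie in $L^{q_+}_{loc}$ (Theorem \ref{minim}). Here $q_+>p$ is given by
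\begin{equation}\label{formula}
q_+(q_+-p)=\frac{p-1}{\Theta_+-1},\qquad
\Theta_+=\min_{b>0}\ \sup_{(e,j)\in\K\setminus\{0\}}\frac{|be+j|-b}{e\cdot j},
\end{equation}
where, with $\psi^*$ the convex conjugate of $\psi(z):=c_2|z|^p$,
\begin{equation}\label{Kconv}
\K=\bigl\{(e,j)\in\R^2\times\R^2:\ c_1|e|^p+\psi^*(j)\le e\cdot j\bigr\}.
\end{equation}
Thus $q_+$ depends only on $p$ and $c_2/c_1$.

More generally, $\K$ may be any coercive, homogeneous and rotation invariant relation between a gradient $e$ and a divergence-free flux $j$. To each such relation we attach two exponents $q_-<p<q_+$. Solutions with gradient integrable to a power above $q_-$ have gradient in $L^{q_+,\infty}_{loc}$, and neither exponent can be improved (Theorems \ref{main} and \ref{sharp}). Two cases deserve to be singled out (see Examples \ref{power} and \ref{quad}).

\begin{itemize}
\item[(i)] \emph{Linear media.} For the operator $\dv(A(x)\g u)$, with $A$ measurable, symmetric and $K^{-1}\le A\le K$,
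\[
q_-=\frac{2K}{K+1},\qquad q_+=\frac{2K}{K-1}
\]
in every dimension $d\ge2$, for equations and for systems.
\item[(ii)] \emph{Mixtures of power-law materials.} For the operator $\dv(a(x)|\g u|^{p-2}\g u)$, with $a$ measurable and $1\le a\le L$,
\begin{equation}\label{qpower}
q_-=\sup_{b>0}\varphi_-(b),\qquad q_+=\inf_{0<b<1<Lb^{p-1}}\varphi_+(b),\qquad
\varphi_\pm(b):=\frac1{1\mp b}+\frac{p-1}{1\mp b^{1-p}/L}.
\end{equation}
In particular, taking $L=1$, a very weak $p$-harmonic map in $W^{1,s}_{loc}$ is a weak solution as soon as $s>q_-$. For $p=3$, for instance, $q_-\approx2.09$.
\end{itemize}

\noindent
That \emph{some} gain of integrability occurs is classical. It is due to Bojarski \cite{Boj} and Meyers \cite{Mey} for linear equations, and to Giaquinta and Giusti \cite{GG} for minimizers. Milton \cite{Mil} proposed that the critical exponents of composites are those of hierarchical laminates. For scalar equations in the plane with $p=2$, the values in (i) follow from Astala's theorem on quasiconformal maps \cite{Ast}; see \cite{LN,PV}, and \cite{Far,AFS} for their optimality among isotropic media. That approach relies on complex analysis. In higher dimensions Iwaniec and Sbordone \cite{IS2} obtained a smaller range, independent of $d$.

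For $p\ne2$ the optimal exponents were, as far as we know, unknown even in the plane. Iwaniec and Sbordone \cite{IS1} and Lewis \cite{Lew} showed that very weak solutions in $W^{1,s}$ are weak solutions when $s$ is close to $p$. It was conjectured in \cite{IS1} that $s>\max\{1,p-1\}$ suffices for the $p$-Laplacian. Colombo and Tione \cite{CT} disproved this by means of staircase laminates. Formula \eqref{qpower} shows that laminates of this type give the true threshold.

For $p=2$ the problem is tied to the quasiconvexity of Burkholder's function \cite{Bur,BM,AIPS} and to the sharp bounds for Beurling-type transforms predicted by Iwaniec \cite{Iwa}. This subject is developing quickly (see \cite{Gue}), and we claim no priority for what such linear bounds yield in case (i). They are not used here.

Our proof has two ingredients. The first is an obstacle problem, which truncates a linear combination of $e$ and $j$ while keeping both differential constraints. It is a vectorial form of partial balayage \cite{GS}. The idea of using an obstacle problem in place of the Calder\'on--Zygmund decomposition comes from the work of Ouyang, Spector and Stockdale \cite{OSS} on Riesz transforms. The second ingredient handles the nonlinearity. When $p\neq2$ the right combination of $e$ and $j$ changes with the height of the truncation. We therefore truncate repeatedly, at slowly decreasing heights, and show that in the limit nothing is lost between two steps (Lemma \ref{mono}).

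The plan is the following. Section 2 defines the exponents and computes them in the cases above. Section 3 describes the truncation scheme, and Section 4 derives from it the estimates for periodic fields. In Section 5 we prove the main theorem and its optimality. Section 6 returns to convex functionals and multiscale homogenization.

\section{Structure cones}

\noindent
We use the following notation.
\begin{itemize}
\item $\M$ is the space of $m\times d$ matrices with the Euclidean product, and $\dv$ acts on rows;
\item $\square=[0,1)^d$, and ``periodic'' means $\square$-periodic;
\item $p'=p/(p-1)$, \ $p_0=\max\{1,p-1\}$, \ $\gamma=\min\{1,p-1\}$;
\item for a pair $X=(e,j)$ we set $[X]=|e|+|j|^{1/(p-1)}$ and $\delta_tX=(te,t^{p-1}j)$;
\item $\nu$ is a fixed unit vector of $\R^2$;
\item $C$ and $\kappa$ are large and small positive constants, which may change from line to line.
\end{itemize}

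\begin{defi}
A \emph{structure cone} is a closed set $\K\subseteq\R^2\times\R^2$, containing a nonzero pair, such that
\begin{itemize}
\item[(i)] $\K$ is invariant under $\delta_t$ for $t>0$, and under $(e,j)\mapsto(Oe,Oj)$ for $O\in O(2)$;
\item[(ii)] $e\cdot j\ge c_0(|e|^p+|j|^{p'})$ on $\K$, for some $c_0>0$.
\end{itemize}
For $e,j\in\M$ we write $(e,j)\in\K$ if some pair of $\K$ has the same values of $|e|$, $|j|$ and $e\cdot j$.
\end{defi}

Let $\av{\cdot}$ denote the mean with respect to a probability measure $\mu$ on $\K$ with $0<\av{e\cdot j}<+\infty$. We call $\Theta_-$ and $\Theta_+$ the infimum and the supremum, over all such $\mu$, of the ratio
\begin{equation}\label{ratio}
\frac{\av{e\cdot\nu}\,\av{j\cdot\nu}}{\av{e\cdot j}} .
\end{equation}
They are finite by (ii) and Young's inequality. Symmetric measures give $\Theta_-\le0$, and Dirac masses give $\Theta_+\ge1$. The function
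\[
\Theta(q):=\frac{(q-1)(q-p+1)}{q(q-p)}=1+\frac{p-1}{q(q-p)}
\]
decreases from $0$ to $-\infty$ on $[p_0,p)$, and from $+\infty$ to $1$ on $(p,+\infty]$.

\begin{defi}
The \emph{critical exponents} $q_-\in[p_0,p)$ and $q_+\in(p,+\infty]$ of $\K$ are defined by $\Theta(q_\pm)=\Theta_\pm$.
\end{defi}

Given a finite $q>p_0$ with $q\ne p$, we put
\[
r:=q-p,\qquad \alpha:=\frac{q-1}{q},\qquad \beta:=\frac{r+1}{q},\qquad \theta:=\frac{\beta}{\alpha+\beta}.
\]
Then $\alpha,\beta,\theta\in(0,1)$ and
\begin{equation}\label{ident}
(q-1)\beta=(r+1)\alpha=r\,\Theta(q)=q\alpha\beta .
\end{equation}
For $t>0$ and $X=(e,j)$ we define
\[
Z_t(X):=\theta\,\frac et+(1-\theta)\frac j{t^{p-1}},\qquad
N_t(X):=t^q\bigl((\alpha+\beta)|Z_t(X)|-\alpha\beta\bigr)-\Theta(q)\,t^r e\cdot j .
\]
Note that $N_t(X)=t^qN_1(\delta_{1/t}X)$. For a unit vector $w$, let $N_t^w$ be obtained from $N_t$ by replacing $|Z_t|$ with $Z_t\cdot w$. By \eqref{ident},
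\begin{equation}\label{deriv}
\partial_tN^w_t(X)=-q\alpha\beta\,t^{q-1}\Bigl(\frac et-w\Bigr)\cdot\Bigl(\frac j{t^{p-1}}-w\Bigr).
\end{equation}

\begin{lem}\label{dual}
Let $q\in[q_-,q_+]$ be finite, with $q>p_0$ and $q\neq p$. There are a constant $c$ with the sign of $r$ and a constant $\kappa_0\ge0$ such that
\begin{equation}\label{neg}
N_t(e,j/c)\le-\kappa_0\,t^r\,e\cdot j\qquad\text{for all }(e,j)\in\K,\ t>0 .
\end{equation}
If $q\ne q_\pm$, then $\kappa_0>0$. If $q=q_\pm$, there is a finitely supported probability measure $\mu$ on $\K$ with
\begin{equation}\label{means}
\av e=\alpha\nu,\qquad\av j=c\beta\nu,\qquad\av{e\cdot j}=cr/q,
\end{equation}
such that, at each point of its support, $\beta e+\alpha j/c$ is a positive multiple of $\nu$ and
\begin{equation}\label{null}
(e-\nu)\cdot(j-c\nu)=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\Theta_*$ be $\Theta_+$ if $r>0$ and $\Theta_-$ if $r<0$. Suppose first that $\Theta_*\ne0$. Take measures whose ratios \eqref{ratio} tend to $\Theta_*$, and dilate them so that $\av{e\cdot j}=1$. By (ii) a subsequence converges weakly, together with its first moments. The limit has $0<\av{e\cdot j}\le1$, so its ratio is $\Theta_*$.

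By Carath\'eodory's theorem, a finitely supported measure has the same three means appearing in \eqref{ratio}. We average it with its mirror image in the axis $\R\nu$, and apply a dilation and possibly a change of sign. This gives an extremal measure $\mu$ with $\av e=\alpha\nu$ and $\av j$ parallel to $\nu$. Define $c$ by $\av j=c\beta\nu$. Then $c$ has the sign of $\Theta_*$, and $\av{e\cdot j}=c\alpha\beta/\Theta_*$.

The quantity $c^{-1}\bigl(\av{e\cdot\nu}\av{j\cdot\nu}-\Theta_*\av{e\cdot j}\bigr)$ is non-positive for every measure and vanishes for $\mu$. Differentiating it along the segment from $\mu$ to a Dirac mass, we get
\begin{equation}\label{first}
(\beta e+\alpha j/c)\cdot\nu\le\alpha\beta+\Theta_*\,e\cdot j/c\qquad\text{on }\K .
\end{equation}
Both sides have $\mu$-mean $2\alpha\beta$, so equality holds on the support of $\mu$.

If $\Theta_*=0$, the convex hull of $\{(e\cdot\nu,j\cdot\nu):(e,j)\in\K\}$ is symmetric and lies in $\{xy\ge0\}$. It is therefore contained in a line, and $j=ae$ on $\K$ for some $a>0$. In this case \eqref{first} holds with $c=-a\alpha/\beta$.

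By rotation invariance, the left side of \eqref{first} can be replaced by $|\beta e+\alpha j/c|$. This is \eqref{neg} for $t=1$, with $\kappa_0=(\Theta(q)-\Theta_*)/c$. The other values of $t$ follow by dilation.

Let now $q=q_\pm$, so that $\Theta_*=\Theta(q)\neq0$ and \eqref{means} holds. On the support of $\mu$ both sides of \eqref{first} are positive and equal to $|\beta e+\alpha j/c|$, which gives the direction of this vector. Moreover $t\mapsto N^\nu_t(e,j/c)$ is non-positive and vanishes at $t=1$. Hence \eqref{null} follows from \eqref{deriv}.
\end{proof}

\begin{rem}
The formula for $\Theta_+$ in \eqref{formula} agrees with our definition. Indeed, the proof of \eqref{first} works with $\alpha=\beta=1$ and gives $|ce+j|\le c+\Theta_+e\cdot j$. Conversely, suppose that $|be+j|\le b+\Theta\,e\cdot j$ on $\K$. Normalizing a measure by $\av{e\cdot\nu}=1$, we find $\av{j\cdot\nu}\le\Theta\av{e\cdot j}$, so that $\Theta_+\le\Theta$.
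\end{rem}

\begin{ex}\label{power}
For $\K=\{(e,a|e|^{p-2}e):1\le a\le L\}$ the exponents are given by \eqref{qpower}, with $\inf\emptyset=+\infty$.

To see this, let $q=q_\pm\in(p_0,+\infty)$, take $\mu$ from Lemma \ref{dual}, and write $c=\pm Lb^{p-1}$ with $b>0$. On the support of $\mu$ the vectors $e$ and $j$ are multiples of $\nu$, and we treat them as numbers. By \eqref{null}, either $e=1$ and $j\ge1$, or $j=c$ and $\pm e\ge b$. By \eqref{means}, $\av{1-e}=1/q$ and $\av{1-j/c}=(p-1)/q$. Let $\sigma$ be the mass of $\{e\ne1\}$. For the upper sign we obtain
\[
\frac1q\le\sigma(1-b),\qquad\frac{p-1}q\le(1-\sigma)\Bigl(1-\frac1c\Bigr),
\]
whence $b<1<c<L$ and $q_+\ge\varphi_+(b)$. For the lower sign both inequalities are reversed, with $-b$ in place of $b$, and $q_-\le\varphi_-(b)$. The case $q_-=p_0$ is covered by the limits of $\varphi_-$ at $0$ and $+\infty$.

Conversely, let $b$ be as in \eqref{qpower} with $q:=\varphi_\pm(b)>p_0$, and let $c=\pm Lb^{p-1}$. Put mass $1/(q(1\mp b))$ at $(\pm b,c)$ and the remaining mass at $(1,1)$. This measure satisfies \eqref{means}, so its ratio is $\Theta(q)$. Hence $q_+\le\varphi_+(b)$ and $q_-\ge\varphi_-(b)$.
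\end{ex}

\begin{ex}\label{quad}
Let $p=2$, $K>1$ and $\K=\{|e|^2+|j|^2\le(K+K^{-1})\,e\cdot j\}$. This cone contains $(e,Ae)$ whenever $A$ is symmetric and $K^{-1}\le A\le K$. We have
\[
\pm4\av{e\cdot\nu}\av{j\cdot\nu}\le\av{|e\pm j|^2}\le\frac{(K\pm1)^2}{K}\av{e\cdot j},
\]
which gives $q_+\ge2K/(K-1)$ and $q_-\le2K/(K+1)$. After multiplying $j$ by $K$, the cone contains that of Example \ref{power} with $L=K^2$. The choice $b=1/K$ then shows that both inequalities are equalities. For $p=2$ the cone \eqref{Kconv} is of this type, up to a factor in $j$, with $K+K^{-1}=2\sqrt{c_2/c_1}$.
\end{ex}

\section{Truncation of periodic pairs}

\begin{defi}
A \emph{periodic pair} is a field $X=(e,j)\in L^1(\square,\M\times\M)$ such that $e$ is the gradient of a periodic function, and $j$ is periodic, divergence-free and of zero mean.
\end{defi}

For a periodic pair in $L^2$, or in $L^p\times L^{p'}$, we have
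\begin{equation}\label{divcurl}
\int_\square e\cdot j\,dy=0 .
\end{equation}

\begin{lem}\label{obst}
Let $(e,j)$ be a periodic pair in $L^2$, let $a,b>0$, and set $Z:=ae+bj$. There are a periodic pair $(e',j')$ in $L^2$ and a measurable set $E\subseteq\square$ such that, up to null sets,
\begin{itemize}
\item[(i)] $(e',j')=(e,j)$ outside $E$;
\item[(ii)] $|ae'+bj'|\le1$ in $\square$, with equality in $E$;
\item[(iii)] $|E|\le\int_E|Z|\,dy$ \ and \ $\int_Ee'\cdot j'\,dy=\int_Ee\cdot j\,dy$.
\end{itemize}
\end{lem}

\begin{proof}
On $W^{1,2}_{per}(\square,\M)$ consider the convex functional
\[
U\mapsto\int_\square\Bigl(\frac12|\g U|^2+|U|-Z\cdot U\Bigr)dy .
\]
It is coercive by Poincar\'e's inequality, because $Z$ has zero mean and $\int|U|$ controls the mean of $U$. Let $U$ be a minimizer and $E:=\{U\ne0\}$. The Euler--Lagrange equation reads
\[
-\Delta U+\zeta=Z,\qquad|\zeta|\le1,\qquad\zeta=U/|U|\ \text{ in }E .
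\]
In particular $U\in W^{2,2}_{per}$. Define
\[
e':=e+a^{-1}\g\dv U,\qquad j':=j+b^{-1}(\Delta U-\g\dv U).
\]
This is a periodic pair in $L^2$, and $ae'+bj'=Z+\Delta U=\zeta$, which gives (ii). The gradient of a Sobolev function vanishes \textit{a.e.} on its zero set. Applying this twice, we get $\g^2U=0$ \textit{a.e.} outside $E$, which gives (i). The second part of (iii) follows from (i) and from \eqref{divcurl} for the two pairs.

Finally we test the equation with $U_\eta:=U/\sqrt{|U|^2+\eta}$, where $\eta>0$. The map $U\mapsto U_\eta$ is the gradient of a convex function, so
\[
\int_\square(Z-\zeta)\cdot U_\eta\,dy=\int_\square\g U\cdot\g U_\eta\,dy\ge0 .
\]
As $\eta\to0$ we obtain $|E|\le\int_EZ\cdot U/|U|\,dy\le\int_E|Z|\,dy$.
\end{proof}

In the rest of the section $q>p_0$ is finite and different from $p$. Lemma \ref{obst}, applied with $Z=Z_t$, does not increase the integral of $N_t$. The next lemma controls $N_t$ at a point which has just been truncated, as the height $t$ is lowered. For $\lambda\in(0,1)$ we put
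\[
\epsilon(\lambda):=\frac{\alpha\beta}{\theta(1-\theta)}\,(\lambda^{-p}-1)^2 .
\]

\begin{lem}\label{mono}
Let $Y=(e,j)\in\M\times\M$, $t>0$ and $k\geq1$. Suppose that $|Z_t(Y)|=1$ and that $|Z_{\lambda^it}(Y)|\le1$ for $i=0,\ldots,k-1$. Then
\[
N_{\lambda^kt}(Y)\le N_t(Y)+\epsilon(\lambda)\bigl(t^q-(\lambda^kt)^q\bigr).
\]
\end{lem}

\begin{proof}
The function $s\mapsto N_s(Y)$ is locally Lipschitz, and $Z_s(Y)=0$ for at most one $s$. Fix any other $s\in(\lambda^kt,t)$ and let $w:=Z_s/|Z_s|$. The two terms of $Z_s$ can be written as
\[
A:=\theta\,\frac es=(\theta+\xi)w+v,\qquad B:=(1-\theta)\frac j{s^{p-1}}=(1-\theta+\eta)w-v,
\]
with $v\cdot w=0$ and $1+\xi+\eta=|Z_s|>0$. By \eqref{deriv},
\[
-\partial_sN_s(Y)=\frac{q\alpha\beta\,s^{q-1}}{\theta(1-\theta)}\,\bigl(\xi\eta-|v|^2\bigr).
\]
It is therefore enough to prove that $\xi\eta-|v|^2\le(\lambda^{-p}-1)^2$. We may assume $\xi\eta>|v|^2$, so that $\xi$ and $\eta$ have the same sign.

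Suppose that both are negative. Then $|\xi|+|\eta|<1$ and $|v|^2<|\xi|(1-|\xi|)$. Hence
\[
|A|^2<(\theta-|\xi|)^2+|\xi|(1-|\xi|)=\theta^2(1-|\xi|)+(1-\theta)^2|\xi|<1 .
\]
In the same way $|B|<1$, and also $|A+B|=1+\xi+\eta<1$. The vector $Z_t=(s/t)A+(s/t)^{p-1}B$ lies in the parallelogram with vertices $0$, $A$, $B$, $A+B$. So $|Z_t|<1$, against the hypothesis.

Thus $\xi,\eta>0$. Choose $t'=\lambda^it$, with $0\le i\le k-1$, such that $\lambda t'\le s\le t'$. Then
\[
1\ge Z_{t'}\cdot w=\frac s{t'}(\theta+\xi)+\Bigl(\frac s{t'}\Bigr)^{p-1}(1-\theta+\eta)\ge\lambda^p(1+\xi+\eta).
\]
It follows that $\xi\eta\le(\lambda^{-p}-1)^2$.
\end{proof}

\begin{prop}\label{stop}
Let $X=(e,j)$ be a periodic pair in $L^2$ and let $0<S<T$. Given an integer $n\ge1$, set $\lambda:=(S/T)^{1/n}$ and $T_k:=\lambda^kT$ for $k=0,\ldots,n$. There are a measurable set $H\subseteq\square$ and a measurable function $\tau:H\to\{T_0,\ldots,T_n\}$ such that, for \textit{a.e.} $y$,
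\begin{equation}\label{before}
|Z_{T_k}(X(y))|\le1\qquad\text{if }y\notin H,\text{ or if }y\in H\text{ and }T_k>\tau(y),
\end{equation}
and
\begin{equation}\label{key}
\int_HN_{\tau(y)}(X(y))\,dy-\Theta(q)\,S^r\int_{\square\setminus H}e\cdot j\,dy\ \ge\ -\epsilon(\lambda)\,T^q .
\end{equation}
\end{prop}

\begin{proof}
Set $X_{-1}:=X$. For $k=0,\ldots,n$, apply Lemma \ref{obst} to $X_{k-1}$ with $Z=Z_{T_k}(X_{k-1})$, and call $X_k=(e_k,j_k)$ and $E_k$ the resulting pair and set. By (ii) and (iii),
\begin{equation}\label{step}
\int_{E_k}\bigl(N_{T_k}(X_{k-1})-N_{T_k}(X_k)\bigr)dy\ge0 .
\end{equation}
Let $H:=\bigcup_kE_k$, and let $\tau(y):=T_k$ for the first $k$ with $y\in E_k$. Then \eqref{before} follows from (i) and (ii).

Fix $y\in H$. Let $t_1>\cdots>t_l$ be the heights $T_k$ for which $y\in E_k$, and let $Y_1,\ldots,Y_l$ be the corresponding values $X_k(y)$. The value at $y$ does not change at the other steps, and $Y_l=X_n(y)$. So the sum over $k$ of the integrands in \eqref{step} at the point $y$ is
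\begin{equation}\label{tele}
N_{t_1}(X(y))+\sum_{i=1}^{l-1}\bigl(N_{t_{i+1}}(Y_i)-N_{t_i}(Y_i)\bigr)-N_{t_l}(Y_l).
\end{equation}
We have $|Z_{t_i}(Y_i)|=1$, and $|Z_{T_k}(Y_i)|\le1$ for $t_{i+1}<T_k\le t_i$. By Lemma \ref{mono}, the $i$-th term of the sum is at most $\epsilon(\lambda)(t_i^q-t_{i+1}^q)$.

For the last term we claim that
\begin{equation}\label{last}
N_{t_l}(Y_l)\ge-\Theta(q)\,S^r\,e_n\cdot j_n-\epsilon(\lambda)\,t_l^q .
\end{equation}
Since $\alpha+\beta>\alpha\beta$, we have $N_t\ge-\Theta(q)t^re\cdot j$ whenever $|Z_t|\ge1$. If $e_n\cdot j_n<0$, we use this at $t=t_l$, together with the fact that $t\mapsto\Theta(q)t^r$ is increasing. If $e_n\cdot j_n\ge0$, then $t\mapsto|Z_t(Y_l)|$ is non-increasing, so $|Z_S(Y_l)|\ge1$. We then use the bound at $t=S$, and compare $N_S(Y_l)$ with $N_{t_l}(Y_l)$ by Lemma \ref{mono}. This proves \eqref{last}.

Hence \eqref{tele} is at most $N_\tau(X)+\Theta(q)S^re_n\cdot j_n+\epsilon(\lambda)T^q$, while its integral over $H$ is non-negative by \eqref{step}. Finally $X_n=X$ outside $H$, so \eqref{divcurl} gives $\int_He_n\cdot j_n=-\int_{\square\setminus H}e\cdot j$.
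\end{proof}

\section{Periodic estimates}

\noindent
From now on $\K$ is a structure cone. We compare a field $X=(e,j)$ with a measurable field $X^0=(e^0,j^0)$ with values in $\K$, and we set
\[
\omega:=[X-X^0],\qquad R:=[X^0]+\omega .
\]
We call $\omega$ a \emph{defect} of $X$. Note that $[X]\le CR$.

\begin{teo}\label{per}
Let $q_-<s_0\le p$ and $s_0\le s<+\infty$. Let $X$ be a periodic pair with $[X]\in L^{s_0}(\square)$ and with a defect $\omega\in L^s(\square)$.
\begin{itemize}
\item[(i)] If $s<q_+$, then $\|R\|_{L^s}\le C\|\omega\|_{L^s}$.
\item[(ii)] If $s>q_+$, then $\displaystyle\int_{\{R>T\}}R^p\,dy\le C\,T^{p-q_+}\|\omega\|_{L^s}^{q_+}$ for every $T>0$.
\end{itemize}
The constants depend only on $\K$, $p$, $s_0$ and $s$.
\end{teo}

The proof rests on two lemmas, one on each side of $p$. In both we take $c$ from Lemma \ref{dual} and divide $j$ and $j^0$ by $c$, keeping the same names. This changes $R$ and $\omega$ by bounded factors, and $X$ is still a periodic pair. Now $e^0\cdot j^0$ has the sign of $r$, and $N_t(X^0)\le0$. We shall use the elementary inequalities
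\begin{gather}
|N_t(X)-N_t(X^0)|\le C\,t^r(t+R)^{p-\gamma}\omega^\gamma,\label{e1}\\
\max\{N_t(X),N_t(X^0)\}\le-\tfrac12\alpha\beta\,t^q\qquad\text{if }t\ge C_1R,\label{e2}\\
4\theta(1-\theta)\,e\cdot j\le t^p|Z_t(X)|^2,\label{e3}\\
(\operatorname{sign}r)\,e\cdot j\ge\kappa R^p\qquad\text{if }\omega\le\kappa_1R .\label{e4}
\end{gather}
Here $C_1$ is large and $\kappa_1$ is small. The first and the last follow from $|e\cdot j-e^0\cdot j^0|\le CR^{p-\gamma}\omega^\gamma$ and the coercivity of $\K$.

\begin{lem}\label{up}
Let $q\in(p,q_+]$ be finite and let $X$ be a periodic pair with $R\in L^p(\square)$. Then, for all $T>0$,
\begin{equation}\label{U}
T^r\int_{\{R>T\}}R^p\,dy\le C\int_\square\min\{R,T\}^r\,R^{p-\gamma}\omega^\gamma\,dy .
\end{equation}
\end{lem}

\begin{proof}
If we mollify $X$ and keep $X^0$, the corresponding $\omega$ and $R$ converge in $L^p$. So we may assume that $X$ is smooth. Call $W$ the integrand on the right of \eqref{U}. By \eqref{e1} and \eqref{e2},
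\[
N_t(X)\le CW\qquad\text{for all }t\le T .
\]
Let $G:=\{R>C_2T,\ \omega\le\kappa_1R\}$. If $C_2$ is large, then \eqref{e3} and \eqref{e4} give, on $G$,
\[
|Z_T(X)|>1,\qquad N_T(X)\le T^r\bigl(CT^{p-1}R+CTR^{p-1}-\kappa R^p\bigr)\le-\tfrac\kappa2\,T^rR^p .
\]
Apply Proposition \ref{stop}. By \eqref{before}, $G\subseteq H$ and $\tau=T$ on $G$. Therefore \eqref{key} yields
\[
\frac\kappa2\,T^r\int_GR^p\le C\int_\square W+\Theta(q)S^r\int_\square|e\cdot j|+\epsilon(\lambda)T^q .
\]
The last two terms disappear when $n\to+\infty$ and then $S\to0$. On $\{R>C_2T\}\setminus G$ we have $\omega>\kappa_1R$, hence $T^rR^p\le CW$. It remains to replace $T$ by $T/C_2$.
\end{proof}

\begin{lem}\label{down}
Let $q\in(q_-,p)$ and let $X$ be a periodic pair with $R\in L^q(\square)$. For $S>0$ set $\Phi_S(t):=\min\{S^rt^p,t^q\}$. Then
\begin{equation}\label{D}
\int_\square\Phi_S(R)\,dy\le C\int_\square\Phi_S(\omega)\,dy ,
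\end{equation}
with $C$ independent of $S$.
\end{lem}

\begin{proof}
Since $q>p_0$ and $\Phi_S$ has growth $q$, we may again assume that $X$ is smooth. Fix $T>S$ so large that $N_T(X)\le0$ everywhere, and apply Proposition \ref{stop} with $\lambda\ge1/2$. Recall that now $r<0$ and $\Theta(q)<0$. Let
\[
V:=N_\tau(X)\ \text{ on }H,\qquad V:=|\Theta(q)|S^re\cdot j\ \text{ outside }H,
\]
so that $\int V\ge-\epsilon(\lambda)T^q$.

Consider first a point where $\omega\le\kappa_1R$. From \eqref{neg}, where $\kappa_0>0$, and from \eqref{e2}, we get $N_t(X^0)\le-\kappa t^r(t+R)^p$ for all $t>0$. If $\kappa_1$ is small, \eqref{e1} gives the same bound for $N_t(X)$, with a smaller $\kappa$. Since $t^r(t+R)^p\ge R^q$, this and \eqref{e4} show that $V\le-\kappa\Phi_S(R)$.

Next we show that $V\le C\Phi_S(R)$ at almost every point. Outside $H$, \eqref{before} and \eqref{e3} give $e\cdot j\le C\min\{S,R\}^p$, which is enough. In $H$ we have $V\le0$ unless $\tau<T$ and $\tau\le C_1R$. In that case \eqref{before} and \eqref{e3}, at the height $\tau/\lambda$, give $e\cdot j\le C\tau^p$. Hence
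\[
V\le C\bigl(\tau^{q-1}R+\tau^{r+1}R^{p-1}+\tau^q\bigr)\le CR^q\le C\Phi_S(R),
\]
where the last step uses $S\le\tau\le C_1R$.

Where $\omega>\kappa_1R$ we have $\Phi_S(R)\le C\Phi_S(\omega)$. So $V\le-\kappa\Phi_S(R)+C\Phi_S(\omega)$ \textit{a.e.} We integrate and let $n\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{per}]
Suppose that $s\le p$. If $s_0=p$, assertion (i) follows from \eqref{divcurl} and from $e\cdot j\ge\kappa R^p-C\omega^p$. If $s_0<p$, we use \eqref{D} with $q=s_0$. For $s=q$ we let $S\to0$. For $s=p$ we multiply by $S^{-r}$ and let $S\to+\infty$. For $q<s<p$ we integrate in $S$, using
\[
\int_0^{+\infty}\Phi_S(t)\,S^{s-q-1}dS=\Bigl(\frac1{s-q}+\frac1{p-s}\Bigr)t^s .
\]

Suppose that $s>p$. By the previous case, $R\in L^p$. If $s<q_+$, choose a finite $q\in(s,q_+]$, multiply \eqref{U} by $T^{s-q-1}$ and integrate over $0<T<M$. We find
\[
\int_\square\min\{R,M\}^{s-p}R^p\le C\int_\square\min\{R,M\}^{s-p}R^{p-\gamma}\omega^\gamma .
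\]
The left side is finite. For $\kappa$ small it absorbs the part of the right side where $\omega\le\kappa R$, and the remaining part is at most $C\int\omega^s$. Letting $M\to+\infty$ completes the proof of (i).

If $s>q_+$, we use \eqref{U} with $q=q_+$. Define $s_1$ by $(q-\gamma)/s_1+\gamma/s=1$, so that $s_1<q$. By H\"older's inequality and (i), the right side of \eqref{U} is at most
$C\|R\|_{L^{s_1}}^{q-\gamma}\|\omega\|_{L^s}^\gamma\le C\|\omega\|_{L^s}^q$.
\end{proof}

\section{Optimal integrability}

\noindent
We now consider fields $X=(\g u,j)$ on $\Om$, with $u\in W^{1,1}_{loc}(\Om,\R^m)$, $j\in L^1_{loc}(\Om,\M)$ and $\dv j=0$ in the sense of distributions. We call them \emph{pairs}. For example, if $\dv\mathcal A(x,\g u)=\dv h$ and $(z,\mathcal A(x,z))\in\K$ for all $x,z$, then $(\g u,\mathcal A(x,\g u)-h)$ is a pair with defect $|h|^{1/(p-1)}$.

The following two theorems form the main result of the paper. Norms on a cube $Q$ refer to the normalized Lebesgue measure, and $\frac12Q$ is the concentric cube of half the side.

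\begin{teo}\label{main}
Let $q_-<s_0\le p$ and $s_0\le s<+\infty$. Let $X$ be a pair with $[X]\in L^{s_0}_{loc}(\Om)$ and with a defect $\omega\in L^s_{loc}(\Om)$. If $s<q_+$, then for every cube $Q\Subset\Om$
\[
\|[X]\|_{L^s(\frac12Q)}\le C\bigl(\|[X]\|_{L^{s_0}(Q)}+\|\omega\|_{L^s(Q)}\bigr).
\]
If $s>q_+$, the same estimate holds with the norm of $L^{q_+,\infty}(\frac12Q)$ on the left. The constant depends only on $\K$, $p$, $s_0$, $s$, $d$ and $m$.
\end{teo}

\begin{teo}\label{sharp}
Let $d\ge2$, $m\geq1$, and let $q$ be one of the exponents $q_\pm$, with $p_0<q<+\infty$. For every $\e>0$ there is a pair $X=(\g u,j)$ on $\square$, equal to a constant plus a periodic pair, such that
\[
\dist(X,\K)\le\e\ \text{ a.e.},\qquad[X]\in L^{q,\infty}(\square),\qquad\g u\notin L^q_{loc}\bigl((0,1)^d\bigr).
\]
If $(\nu,c\nu)\in\K$, with $c$ as in Lemma \ref{dual}, we can achieve $\dist(X,\K)\le\e(1+[X])^{-p}$.
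\end{teo}

We prepare the proofs with two lemmas.

\begin{lem}\label{local}
Let $X$ be a pair on $\square$ with defect $\omega$, and let $Q\Subset(0,1)^d$ be a cube. Let $p_0<\sigma\le\sigma'\le(1+1/d)\sigma$, and suppose that $[X]\in L^\sigma(\square)$ and $\omega\in L^{\sigma'}(\square)$. Then there is a periodic pair $X'$ with $[X']\in L^\sigma$, having a defect $\omega'$ such that
\[
\|\omega'\|_{L^{\sigma'}}\le C\bigl(\|[X]\|_{L^\sigma}+\|\omega\|_{L^{\sigma'}}\bigr),
\]
and whose comparison field equals $X^0$ on $Q$.
\end{lem}

\begin{proof}
We may suppose that $u$ has zero mean. Take a cut-off function $\eta$, compactly supported in $(0,1)^d$ and equal to $1$ on $Q$, with $0\le\eta\le1$ and with $\eta$ and $\eta^{p-1}$ of class $C^1$. Let $v$ be a periodic solution of
\[
\Delta v=\dv(\eta^{p-1}j)=j\,\g(\eta^{p-1}),
\]
and let $\bar\jmath$ be the mean of $\eta^{p-1}j$. Then
\[
X':=\bigl(\g(\eta u),\ \eta^{p-1}j-\g v-\bar\jmath\,\bigr)
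\]
is a periodic pair. We compare it with $\delta_\eta X^0\in\K$, which gives
\[
\omega'\le C\bigl(\omega+|u|+|\g v|^{1/(p-1)}+|\bar\jmath|^{1/(p-1)}\bigr).
\]
The function $u$ is controlled in $W^{1,\sigma}$ by $\g u$. By the Calder\'on--Zygmund inequality, $\g v$ is controlled in $W^{1,\sigma/(p-1)}$ by $j$. We conclude by the embedding $W^{1,a}\subseteq L^{(1+1/d)a}$, valid for $a\ge1$.
\end{proof}

The second lemma is the usual building block of convex integration (see \cite{MS}). A piecewise affine map may have countably many pieces.

\begin{lem}\label{split}
Let $D$ be a $2\times2$ matrix of rank one, let $\sigma>0$, and let $O\subseteq\R^2$ be bounded and open. For every small $\eta>0$ there is a piecewise affine Lipschitz map $\phi:\overline O\to\R^2$, vanishing on $\partial O$, whose gradient is \textit{a.e.} within $\eta$ of $\{D,-\sigma D\}$. Moreover the sets $\{\g\phi=-\sigma D\}$ and $\{|\g\phi+\sigma D|\le\eta\}$ both have measure between $(1-\eta)|O|/(1+\sigma)$ and $(1+\eta)|O|/(1+\sigma)$.
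\end{lem}

\begin{proof}
Write $D=a\otimes w$, and cover $O$ up to a null set by disjoint squares $Q\Subset O$. On each of them take $a\min\{\chi(x\cdot w),\eta'\dist(x,\partial Q)\}$, where $\chi\ge0$ is a sawtooth function with slopes $1$ and $-\sigma$, minimum $0$ and small period. The gradient equals $D$ or $-\sigma D$, in nearly the right proportions, except on polygons of arbitrarily small measure, where it is at most $\eta'|a|$. On these polygons add the same construction with $\eta'/2$, and so on. It suffices to take $2\eta'|a|\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $[X]\in L^\sigma$ on some cube, with $s_0\le\sigma\le s$, and let $\sigma\le\sigma'\le\min\{s,(1+1/d)\sigma\}$. We rescale the cube to $\square$ and apply Theorem \ref{per} to the pair $X'$ of Lemma \ref{local}. On any smaller concentric cube we obtain a bound for $[X^0]$, hence for $[X]$. The bound is in $L^{\sigma'}$ if $\sigma'<q_+$, and in $L^{q_+,\infty}$ if $\sigma'>q_+$. Starting from $\sigma=s_0$, finitely many such steps, on cubes between $Q$ and $\frac12Q$, give the result.
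\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
It is enough to treat $d=2$ and $m=1$, since we can add dummy variables and zero components. We identify $(e,j)$ with the $2\times2$ matrix with rows $e$ and $j^\perp$. Gradients of planar maps are then pairs, and the matrices of rank at most one are those with $e\cdot j=0$. We build a staircase laminate, in the spirit of \cite{Far,AFS}.

Let $\mu$ be the measure of Lemma \ref{dual}, with atoms $Y_1,\ldots,Y_I$ and weights $\mu_1,\ldots,\mu_I$. None of the atoms is zero. Put
\[
P(t):=\delta_t(\nu,c\nu),\qquad D_i:=Y_i-P(1).
\]
By \eqref{null}, each $\delta_tD_i$ has rank at most one. By \eqref{means},
\begin{equation}\label{drift}
\sum_i\mu_i\,\delta_tD_i=-\frac tq\,P'(t).
\end{equation}
For a small $\e$ define
\[
t_0:=1,\qquad h_k:=\e\,t_k^{-2p-1},\qquad t_{k+1}:=t_k+h_k,\qquad\sigma_{k,i}:=q\mu_ih_k/t_k .
\]
Then $t_k\to+\infty$.

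Stage $k$ of the construction consists of one splitting for each $i$ with $D_i\ne0$. The current matrix $A$ is split into the \emph{terminal} matrix $A+\delta_{t_k}D_i$ and the new current matrix $A-\sigma_{k,i}\delta_{t_k}D_i$, the latter with weight $1/(1+\sigma_{k,i})$. If $D_i=0$, we simply declare a portion $\sigma_{k,i}/(1+\sigma_{k,i})$ terminal.

Let $A_k$ be the current matrix at the beginning of stage $k$. By \eqref{drift}, $A_{k+1}=A_k+h_kP'(t_k)$. Since
\[
\sum_{l\ge k}|P(t_{l+1})-P(t_l)-h_lP'(t_l)|\le C\sum_{l\ge k}h_l^2t_l^p\le C\e\,t_k^{-p},
\]
we can choose $A_0$ so that $|A_k-P(t_k)|\le C\e t_k^{-p}$ for all $k$. During stage $k$ the current matrices are then within $C\e t_k^{-p}$ of $P(t_k)$, and the terminal ones are within $C\e t_k^{-p}$ of $\delta_{t_k}Y_i\in\K$. As $\sum_k(h_k/t_k)^2$ converges, the weight of $A_k$ satisfies
\[
\prod_{l<k}\prod_i(1+\sigma_{l,i})^{-1}\asymp\exp\Bigl(-q\sum_{l<k}\frac{h_l}{t_l}\Bigr)\asymp t_k^{-q}.
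\]

To realize the splittings we start from the map $A_0x$ on $(0,1)^2$. At each splitting we add, on the pieces which are still active, a map given by Lemma \ref{split}. We choose the accuracies $\eta$ with sum at most $\e$, and with $\eta\le\e t_k^{-p}$ in stage $k$. The pieces where $\g\phi$ is close to $-\sigma D$ remain active.

Let $O_k$ be the active set at the beginning of stage $k$. For $\e$ small,
\begin{equation}\label{tails}
|O_k|\asymp t_k^{-q},\qquad|\g u|\asymp[X]\asymp t_k\quad\text{on }O_k\setminus O_{k+1}.
\end{equation}
Since $q>p_0$, the maps converge in $W^{1,1}$, with affine boundary values. The limit satisfies $\dist(X,\K)\le C\e$. By \eqref{tails}, $[X]\in L^{q,\infty}$ and $\int|\g u|^q=+\infty$. The integral diverges on each active piece as well, and some of these are relatively compact in $(0,1)^2$.

If $P(1)\in\K$, we keep active only the pieces where $\g\phi$ is exactly $-\sigma D$. The errors then do not accumulate, and the pieces dropped in this way are close to $P(t_k)\in\K$. So \eqref{tails} still holds, and $\dist(X,\K)\le C\e t_k^{-p}$ on $O_k\setminus O_{k+1}$. Renaming $\e$ completes the proof.
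\end{proof}

\begin{rem}
In Example \ref{power} with $L>1$ we found $1<c<L$ for $q=q_+$, so the last assertion of Theorem \ref{sharp} applies. It gives a weak solution of $\dv(a|\g u|^{p-2}\g u)=\dv h$, with $1\le a\le L$ and $h$ bounded and arbitrarily small, whose gradient is not in $L^{q_+}_{loc}$.

For $q=q_-$, Theorem \ref{sharp} shows that Theorem \ref{main} fails when $p_0<s_0<q_-$. The examples have an arbitrarily small bounded defect; exact very weak $p$-harmonic functions of infinite energy are constructed in \cite{CT}. We do not decide the borderline case $s_0=q_-$.
\end{rem}

\section{Multiscale homogenization}

\noindent
In this section $\K$ is the cone \eqref{Kconv}. It contains the pairs $(e,pa|e|^{p-2}e)$ with $c_1\le a\le c_2$, so $q_+<+\infty$ by Example \ref{power}.

\begin{teo}\label{minim}
Under Assumptions \ref{a1} and \ref{a2}, every local minimizer of \eqref{fun} satisfies
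\[
\|\g u\|_{L^{q_+,\infty}(\frac12Q)}\le C\bigl(1+\|\g u\|_{L^p(Q)}\bigr)\qquad\text{for all cubes }Q\Subset\Om,
\]
with $C=C(p,c_1,c_2,d,m)$. For all $d\ge2$ and $m\ge1$ there is an integrand satisfying the same assumptions, with a minimizer whose gradient is not in $L^{q_+}_{loc}$.
\end{teo}

\begin{proof}
Put $e:=\g u$. By convex duality \cite{ET}, there is a divergence-free $j\in L^{p'}(Q,\M)$ with $j\in\partial_zf(x,e)$ \textit{a.e.} Since $f(x,e)+f^*(x,j)=e\cdot j$ and $f^*\ge\psi^*-c_2$, we have
\begin{equation}\label{gap}
\Gamma(e,j):=c_1|e|^p+\psi^*(j)-e\cdot j\le c_2 .
\end{equation}
In particular $|j|\le C(1+|e|^{p-1})$. The function $\Gamma$ is convex in $j$, and $\Gamma(e,\g\psi(e))=-(c_2-c_1)|e|^p$. Hence $(e,j^0)\in\K$ for
\[
j^0:=(1-\sigma)j+\sigma\g\psi(e),\qquad\sigma:=\frac{c_2}{c_2+(c_2-c_1)|e|^p}.
\]
Moreover $|j-j^0|\le C$. So $(e,j)$ has a bounded defect, and Theorem \ref{main} gives the estimate.

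For the example, take $\mu$ and $c$ from Lemma \ref{dual} with $q=q_+$. Average the images of $\mu$ under $\delta_t$ with respect to $q\,t^{-q-1}dt$ on $(1,+\infty)$. By \eqref{means}, the resulting probability measure on $\K$ has $\av e=\nu$, $\av j=c\nu$ and $\av{e\cdot j}=c$. Jensen's inequality gives $\Gamma(\nu,c\nu)\le0$, that is, $(\nu,c\nu)\in\K$.

We have $|\g\Gamma(X)|\le C(1+[X])^p$. So, for $\e$ small, the last assertion of Theorem \ref{sharp} provides a pair $(e,j)=(\g u,j)$ which satisfies \eqref{gap}. Define
\begin{equation}\label{extremal}
f(x,z):=\max\bigl\{c_1|z|^p,\ c_1|e(x)|^p+j(x)\cdot(z-e(x))\bigr\}.
\end{equation}
By \eqref{gap} and the inequality $j\cdot z\le\psi^*(j)+c_2|z|^p$, this integrand satisfies both assumptions. Since $j\in\partial_zf(x,\g u)$ is divergence-free and belongs to $L^{p'}$, the function $u$ is a minimizer.
\end{proof}

The estimate applies to the functionals \eqref{multi}, uniformly with respect to $\e$, to the scales $\rho_k$ and to their number. It also quantifies the effect of the exceptional sets in \cite{Bar}.

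Following that paper, we call a function of $(y,z)\in\square^n\times\M$ \emph{admissible} if it is continuous on $Y^n\times\M$ for compact sets $Y\subseteq\square$ of measure arbitrarily close to $1$. For $n=1$, every integrand satisfying Assumptions \ref{a1} and \ref{a2} is admissible. The homogenized integrand is
\[
f_{hom}(z):=\inf\int_{\square^n}f\Bigl(y,z+\sum_{k=1}^n\g_{y^k}\phi_k(y^1,\ldots,y^k)\Bigr)dy,
\]
where the infimum is over $\phi_k\in L^p(\square^{k-1},W^{1,p}_{per}(\square,\R^m))$.

\begin{teo}\label{stab}
Let $f$ and $g$ be admissible integrands on $\square^n\times\M$ satisfying Assumptions \ref{a1} and \ref{a2}. Suppose that $f(y,\cdot)=g(y,\cdot)$ outside a set $E\subseteq\square^n$ whose characteristic function is admissible. Then
\[
|f_{hom}(z)-g_{hom}(z)|\le C\,|E|^{1-p/q_+}(1+|z|)^p ,
\]
where $C$ depends only on $p$, $c_1$ and $c_2$. For $d\ge2$ the exponent cannot be increased, even when $n=1$.
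\end{teo}

\begin{proof}
Let $n=1$. Take a solution $e=z+\g\phi$ of the cell problem for $f$, and a periodic divergence-free flux $j\in\partial_zf(y,e)$. The mean $\bar\jmath$ of $j$ is bounded by $C(1+|z|)^{p-1}$. As in the previous proof, the periodic pair $(\g\phi,j-\bar\jmath)$ has a defect bounded by $C(1+|z|)$, with a comparison field whose first component is $e$. Theorem \ref{per}(ii) gives, for all $T>0$,
\[
\int_E|e|^p\,dy\le T^p|E|+C\,T^{p-q_+}(1+|z|)^{q_+}.
\]
We choose $T=(1+|z|)|E|^{-1/q_+}$ and use $g_{hom}(z)\le f_{hom}(z)+c_2\int_E(1+|e|^p)$. Exchanging $f$ and $g$ gives the estimate.

For general $n$ we apply this to the periodic integrands $f(hx,h^2x,\ldots,h^nx,z)$ and $g(hx,h^2x,\ldots,h^nx,z)$, where $h$ is a positive integer. By \cite[Theorem 4.6]{Bar}, the measure of $\{x\in\square:(hx,\ldots,h^nx)\in E \bmod 1\}$ tends to $|E|$. By \cite[Theorem 5.3]{Bar}, the corresponding functionals $\Gamma$-converge to those with integrands $f_{hom}$ and $g_{hom}$. Affine boundary values are compatible with this convergence \cite[Theorem 21.1]{DM}. Together with Jensen's inequality, this shows that the minima of the cell problems tend to $f_{hom}(z)$ and $g_{hom}(z)$. The estimate passes to the limit.

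For optimality, take the integrand \eqref{extremal} on $\square$, and let $z$ be the mean of $\g u$. Then $f_{hom}(z)=c_1\int|\g u|^p$. Let $u_k$ be the function at the beginning of stage $k$ in the proof of Theorem \ref{sharp}. Let $g$ equal $c_1|\cdot|^p$ on $O_k$ and $f$ elsewhere. Testing the cell problem for $g$ with $u_k$, we find
\[
f_{hom}(z)-g_{hom}(z)\ge c_1\int_{O_k}\bigl(|\g u|^p-|\g u_k|^p\bigr)dy .
\]
On $O_k$ the gradient $\g u_k$ is constant, of size $t_k$, and equal to the mean of $\g u$. By \eqref{tails}, $|\g u|\ge2|\g u_k|$ on a fixed fraction of $O_k$. The strict convexity and the homogeneity of $|\cdot|^p$ bound the last integral from below by $\kappa t_k^p|O_k|\asymp|O_k|^{1-p/q_+}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ast} K. Astala, Area distortion of quasiconformal mappings, \emph{Acta Math.} 173 (1994).

\bibitem{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008).

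\bibitem{AIPS} K. Astala, T. Iwaniec, I. Prause, E. Saksman, Burkholder integrals, Morrey's problem and quasiconformal mappings, \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem{BM} A. Baernstein II, S. Montgomery-Smith, Some conjectures about integral means of $\partial f$ and $\bar\partial f$, in \emph{Complex Analysis and Differential Equations}, Uppsala, 1999.

\bibitem{Bar} M. Barchiesi, Multiscale homogenization of convex functionals with discontinuous integrand, \emph{J. Convex Anal.} 14 (2007); arXiv:math/0506409.

\bibitem{Boj} B. Bojarski, Generalized solutions of a system of differential equations of first order and of elliptic type with discontinuous coefficients, \emph{Mat. Sb.} 43 (1957).

\bibitem{Bur} D. L. Burkholder, Boundary value problems and sharp inequalities for martingale transforms, \emph{Ann. Probab.} 12 (1984).

\bibitem{CT} M. Colombo, R. Tione, Non-classical solutions of the $p$-Laplace equation, \emph{J. Eur. Math. Soc.}

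\bibitem{DM} G. Dal Maso, \emph{An Introduction to $\Gamma$-Convergence}, Birkh\"auser, 1993.

\bibitem{ET} I. Ekeland, R. Temam, \emph{Convex Analysis and Variational Problems}, SIAM, 1999.

\bibitem{Far} D. Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003).

\bibitem{GG} M. Giaquinta, E. Giusti, On the regularity of the minima of variational integrals, \emph{Acta Math.} 148 (1982).

\bibitem{Gue} A. Guerra, Quasiconvexity of the Burkholder function on symmetric matrices, arXiv:2608.23388.

\bibitem{GS} B. Gustafsson, M. Sakai, Properties of some balayage operators, with applications to quadrature domains and moving boundary problems, \emph{Nonlinear Anal.} 22 (1994).

\bibitem{Iwa} T. Iwaniec, Extremal inequalities in Sobolev spaces and quasiconformal mappings, \emph{Z. Anal. Anwendungen} 1 (1982).

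\bibitem{IS1} T. Iwaniec, C. Sbordone, Weak minima of variational integrals, \emph{J. Reine Angew. Math.} 454 (1994).

\bibitem{IS2} T. Iwaniec, C. Sbordone, Quasiharmonic fields, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001).

\bibitem{LN} F. Leonetti, V. Nesi, Quasiconformal solutions to certain first order systems and the proof of a conjecture of G. W. Milton, \emph{J. Math. Pures Appl.} 76 (1997).

\bibitem{Lew} J. L. Lewis, On very weak solutions of certain elliptic systems, \emph{Comm. Partial Differential Equations} 18 (1993).

\bibitem{Mey} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} (3) 17 (1963).

\bibitem{Mil} G. W. Milton, Modelling the properties of composites by laminates, in \emph{Homogenization and Effective Moduli of Materials and Media}, Springer, 1986.

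\bibitem{MS} S. M\"uller, V. \v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, \emph{Ann. of Math.} 157 (2003).

\bibitem{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform, preprint, 2026 (quoted from memory; no result of it is used).

\bibitem{PV} S. Petermichl, A. Volberg, Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular, \emph{Duke Math. J.} 112 (2002).

\end{thebibliography}

\end{document}
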